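\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks
\let\pa=\partial
\let\al=\alpha
\def\R{\mathbf R}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\Ai{\operatorname{Ai}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[The trailing edge problem]{The trailing edge problem for the steady triple-deck equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
At the trailing edge of a flat plate the boundary layer turns into a wake. The pressure in the Prandtl equation then becomes an unknown, tied to the displacement function $A$ by an interaction law. The resulting triple-deck problem contains no small parameter. We solve it for the two local laws: $p=-A'$, which describes a supersonic stream, and $p=-A''$, which describes wall jets and free convection. We construct a classical solution in the whole half plane, without reverse flow. We also prove the three asymptotic laws predicted by the formal theory: Lighthill's exponential upstream influence, the Hakkinen--Rott exponents at the edge, and convergence to Goldstein's wake downstream. The main observation is that an increasing $A$ prevents both separation on the plate and reversal in the wake.
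\end{abstract}

\maketitle

\section{Introduction}

We consider the Prandtl equation near the trailing edge of the plate $\{x<0,\ y=0\}$:
\begin{equation}\label{eq:TD}
\left\{
\begin{aligned}
&u\pa_xu+v\pa_yu-\pa_y^2u=-p'(x),\quad \pa_xu+\pa_yv=0,\quad (x,y)\in\R\times\R_+,\\
&u|_{y=0}=v|_{y=0}=0\ \ (x<0),\qquad \pa_yu|_{y=0}=v|_{y=0}=0\ \ (x>0),\\
&\lim_{y\to+\infty}(u-y)=A(x),\qquad \lim_{x\to-\infty}u=y,\qquad \lim_{x\to\pm\infty}p=0.
\end{aligned}
\right.
\end{equation}
The pressure $p$ and the displacement function $A$ are both unknown. They are related by the interaction law
\begin{equation}\label{eq:law}
p=-\frac{d^nA}{dx^n},\qquad n=1\ \text{ or }\ n=2.
\end{equation}
The shear flow $u=y$ is the part of the oncoming boundary layer next to the wall.

On a semi-infinite plate the classical theory is well developed. Oleinik's solutions \cite{OS} converge downstream to the Blasius profile, as Serrin \cite{Se} proved. Rates were obtained by Iyer \cite{Iy} and by Wang and Zhang \cite{WZ}, and the sharp rate by Jia, Lei and Yuan \cite{JLY}. This description breaks down where the plate ends. Goldstein \cite{Go} found that, at constant pressure, the flow just behind the edge is
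\begin{equation}\label{eq:Gold}
\begin{gathered}
u=x^{1/3}G'(y/x^{1/3}),\qquad 3G'''+2GG''-(G')^2=0,\\
G(0)=G''(0)=0,\qquad G'>0,\qquad \lim_{\eta\to+\infty}(G'(\eta)-\eta)=A_*\approx0.892 .
\end{gathered}
\end{equation}
Its displacement $A_*x^{1/3}$ has infinite slope at the edge, so its effect on the pressure cannot be neglected. Stewartson \cite{St} and Messiter \cite{Me} were thereby led to \eqref{eq:TD}. Their work, with that of Neiland \cite{Ne} and of Stewartson and Williams \cite{SW}, founded triple-deck theory.

The interaction law depends on the flow outside the layer. For a subsonic stream, $p$ is the Hilbert transform of $A'$. For a supersonic stream, at any Mach number, the law is \eqref{eq:law} with $n=1$; this problem was solved numerically by Daniels \cite{Da}. The law with $n=2$ governs two incompressible flows: free convection at the end of a heated vertical plate \cite{ML}, and a wall jet leaving a plate \cite{Sm}.

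Much less is known rigorously. The unsteady triple-deck system is locally well posed for analytic data \cite{IV} and can be ill posed otherwise \cite{DG}. The steady results known to us are either perturbative, such as the local rigidity of the shear flow proved by Iyer and Maekawa \cite{IM}, or treat a prescribed displacement over a no-slip wall, as in the thesis of Planti\'e \cite{Pl}. Problem \eqref{eq:TD} is of neither kind. It has no parameter, and its solution is at distance of order one from the shear flow. Moreover, the pressure gradient behind the edge is adverse and unbounded, exactly where the velocity is smallest. A prescribed adverse gradient can destroy the solution of the Prandtl equation \cite{DM,SWZ,DGIM}, so one has to show that the interaction prevents this.

We call $(u,v,p,A)$ a classical solution if it has the following regularity. The function $u$ is continuous on $\R\times[0,\infty)$, and $A\in C^n(\R)$. For $x\ne0$, the function $p$ is $C^1$, the functions $\pa_yu$, $\pa_y^2u$, $v$ are continuous up to $y=0$, and $\pa_xu$, $\pa_yv$ are continuous in $y>0$. Our first result is the following.

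\begin{theorem}\label{thm:ex}
Let $n=1$ or $n=2$. The problem \eqref{eq:TD}--\eqref{eq:law} has a classical solution, smooth for $x>0$, with the following properties.

1. $u>0$ everywhere off the plate, including the center line of the wake. Moreover $A>0$ and $A'>0$ on $\R$.

2. For $x<0$ we have $p<0$, $p'\le0$, $\pa_y^2u\le0$ and $\pa_yu(x,0)>1$, and
$$0<\int_{-\infty}^0\big(\pa_yu(x,0)-1\big)\,dx<+\infty .$$
\end{theorem}

The second result describes this solution upstream, at the edge and downstream.

\begin{theorem}\label{thm:as}
The solution of Theorem \ref{thm:ex} has the following behavior.

1. Let $\kappa=(-3\Ai'(0))^{3/(3n+1)}$, where $\Ai$ is the Airy function. For some $b>0$,
$$A(x)\sim be^{\kappa x},\qquad p(x)\sim-b\kappa^ne^{\kappa x}\qquad\text{as }x\to-\infty.$$

2. There are $c,C>0$ such that, for small $x>0$,
$$cx^{2/3}\le p(x)-p(0)\le Cx^{2/3},\qquad cx^{1/3}\le u(x,0)\le Cx^{1/3}.$$

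3. As $x\to+\infty$, we have $x^{-1/3}u(x,x^{1/3}\eta)\to G'(\eta)$ locally uniformly in $\eta\ge0$, and
$$A(x)\sim A_*x^{1/3},\qquad A'(x)\sim\tfrac13A_*x^{-2/3}.$$
\end{theorem}

\begin{remark}
For $n=1$, the number $\kappa\approx0.827$ is Lighthill's exponent of upstream influence \cite{Li}. The exponents in part 2 are those of the similarity solution of Hakkinen and Rott \cite{HR}. In the formal theory, the integral in Theorem \ref{thm:ex} gives the trailing edge correction to the drag. To our knowledge, Theorem \ref{thm:ex} is the first existence theorem for a trailing edge flow in triple-deck theory, and the first for a steady problem of this theory with an interaction law and no smallness assumption.
\end{remark}

\begin{remark}
We do not prove uniqueness, and we do not derive \eqref{eq:TD} from the Navier--Stokes equations. The subsonic law, which is the one in \cite{St,Me}, is not covered. With that law the flow on the plate can no longer be chosen from a one-parameter family, as it is below.
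\end{remark}

We work in the Von Mises coordinates $(x,\psi)$, where $\psi=\int_0^yu\,dy'$. Throughout the paper,
$$P=-p,\qquad F=P',\qquad \al=A',\qquad w=u^2,\qquad B=\tfrac12w-P.$$
Thus $B$ is the Bernoulli function, and $\omega:=\pa_\psi B=\pa_yu$. The problem becomes
\begin{equation}\label{eq:VM}
\pa_xB=u\,\pa_\psi^2B,\qquad u=\sqrt{2(B+P)},\qquad \cA(w)=A,\qquad P=\frac{d^nA}{dx^n},
\end{equation}
with $w(x,0)=0$ for $x<0$, with $\omega(x,0)=0$ for $x>0$, and with $B-\psi$ bounded in $\psi$. Here
\begin{equation}\label{eq:A}
\cA(w)=\int_0^\infty\Big(\frac1{\sqrt{2\psi}}-\frac1{\sqrt w}\Big)d\psi .
\end{equation}

As in \cite{Se,WZ}, the estimates come from the maximum principle. They are organized around the inequality $\al\ge0$. On the plate it forces a favorable pressure gradient, and the interaction law then keeps $\al$ positive. This gives a solution which leaves the shear flow at $x=-\infty$ and reaches arbitrarily large amplitude (Section 3). In the wake, $\al\ge0$ gives the lower bounds $u\ge\frac13\sqrt\psi$ and $u(x,0)\ge A(x)-A(0)$, however adverse the pressure gradient is (Section 4). It remains to choose the point of the first solution at which the plate ends. If it ends too early, $\al$ becomes negative; if it ends too late, $A$ grows too fast. A shooting argument finds a point in between.

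Shooting on the position of the edge is the rigorous counterpart of the numerical procedure in \cite{Da}. The discretization in $x$ that we use on the plate is close to the one used for a prescribed increasing displacement in \cite{Pl}.

\section{Displacement functional and Von Mises coordinates}

The letters $c,C$ denote positive constants which may change from line to line.

\subsection{The displacement functional}

For $w>0$ with $w-2\psi$ bounded, \eqref{eq:A} defines $\cA(w)\in[-\infty,+\infty)$. This functional is strictly increasing where it is finite.

\begin{lemma}\label{lem:A}
(a) For $q\ge0$ we have $\cA(2\psi+q^2)=q$. If $w\ge2\psi$, then
$$\int_0^\infty\big(w^{-1/2}-(w+q^2)^{-1/2}\big)d\psi\le q.$$

(b) Suppose that $B_i\to B$ pointwise, that $B_i-\psi$ and the numbers $P_i$ are uniformly bounded, that $w_i=2(B_i+P_i)\ge\psi/9$, and that $\cA(w_i)\to A$. Then $P_i$ converges to the unique $P$ such that $B+P>0$ on $(0,\infty)$ and $\cA(2(B+P))=A$.
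\end{lemma}

\begin{proof}
The identity in (a) is a direct computation. The inequality follows from it, because the integrand decreases with $w$. In (b), every limit point of $P_i$ satisfies the stated equation by dominated convergence. There is at most one solution by monotonicity.
\end{proof}

\subsection{A comparison lemma and a barrier}

\begin{lemma}\label{lem:com}
Let $0\le u\le C(1+\sqrt\psi)$ on $[0,X]\times[0,\infty)$. Let $d$ be continuous and bounded above. Assume that $\pa_xd\le u\pa_\psi^2d$ for $x,\psi>0$, that $\pa_\psi d(x,0)\ge0$ for $x>0$, and that $d(0,\cdot)\le0$. Then $d\le0$.
\end{lemma}

\begin{proof}
For $K$ large and any $\varepsilon>0$, the function $d-\varepsilon e^{Kx}(1+(\psi-1)^2)$ cannot have a positive maximum, either in the interior or on $\psi=0$.
\end{proof}

Define $g$ by $g'(0)=0$ and $g''(t)=2g(0)t^{-1/2}e^{-\frac43t^{3/2}}$, where $g(0)>0$ is chosen so that $g'(\infty)=1$. Then $g-tg'=g(0)e^{-\frac43t^{3/2}}$, and $g(t)-t$ is positive and decreases to $0$. The function $\cB=x^{2/3}g(\psi/x^{2/3})$ is convex in $\psi$ and satisfies
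\begin{equation}\label{eq:cB}
\pa_x\cB=\tfrac13\sqrt\psi\,\pa_\psi^2\cB,\qquad \pa_\psi\cB(x,0)=0,\qquad \cB(0,\psi)=\psi .
\end{equation}
Since $\cA(2g)>0$, continuity and scaling give constants $c_1,c_2>0$ such that
\begin{equation}\label{eq:c12}
\cA\big(2\cB-2c_2x^{2/3}\big)=c_1x^{1/3}.
\end{equation}

\subsection{Return to the physical variables}\label{sec:back}

Given a solution of \eqref{eq:VM} with $u\ge c\sqrt\psi$, set
$$y=\int_0^\psi\frac{d\psi'}u=\sqrt{2\psi}-A+\int_\psi^\infty\Big(\frac1{\sqrt{2\psi'}}-\frac1u\Big)d\psi'.$$
Then $u-y\to A$ as $\psi\to\infty$. Where $\pa_xw$ is continuous and bounded, put
\begin{equation}\label{eq:v}
v=u\,\pa_xy=u\Big(-\al+\int_\psi^\infty\frac{\pa_xw}{2u^3}\,d\psi'\Big).
\end{equation}
Then $\pa_y^2u=u\pa_\psi^2B$, and $(u,v)$ solves the first line of \eqref{eq:TD}.

\section{The flow on the plate}

In this section we impose $w(x,0)=0$ for all $x$. We write
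$$\tau=\omega|_{\psi=0},\qquad \sigma=\tau-1,\qquad \phi=-u\pa_\psi^2B,\qquad \bar F=2\al A+3\al^{3/4}P^{1/4}.$$
Thus $\phi=-\pa_y^2u$ and $\pa_xw=2(F-\phi)$.

\subsection{The discrete problem}

Fix a step $k>0$. Start from $w_0=2\psi$, $A_0=P_0=0$ and $\al_0=k$. Set
$$\al_{j+1}=k+P_j\ \ (n=1),\qquad \al_{j+1}=\al_j+kP_j\ \ (n=2),\qquad A_{j+1}=A_j+k\al_{j+1}.$$
Then look for a function $w_{j+1}$ and a number $F_{j+1}$ such that
\begin{equation}\label{eq:step}
w_{j+1}-w_j=k\sqrt{w_{j+1}}\,w_{j+1}''+2kF_{j+1},\quad w_{j+1}(0)=0,\quad \cA(w_{j+1})=A_{j+1},
\end{equation}
and put $P_{j+1}=P_j+kF_{j+1}$. The quantities $u_j,\omega_j,\sigma_j,\phi_j,\bar F_j$ are defined as above.

\begin{lemma}\label{lem:plate}
Every step has a solution such that $F_j>0$, $w_j$ is concave, and $2\psi\le w_j\le2\psi+2P_j$. Moreover,
\begin{equation}\label{eq:pl}
0\le\phi_j,\,F_j\le\bar F_j,\qquad \sigma_j^3\le6\bar F_j^2P_j,\qquad A_j^2\le2\min(1,\sigma_j)P_j .
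\end{equation}
\end{lemma}

\begin{proof}
\emph{Existence.} For a number $F\ge0$ put $f=w_j+2kF$, and consider
$$w''=\frac{w-f}{k\sqrt w},\qquad w(0)=0,\qquad w-2\psi\ \text{bounded}.$$
The right-hand side increases with $w$ and decreases with $f$. A bounded difference of two solutions that is convex where it is positive, and vanishes at $0$, is nonpositive. Hence the comparison principle holds.

The function $2\psi$ is a subsolution and the concave function $f$ is a supersolution. So there is a unique solution, and $2\psi\le w\le f$. It is concave, and it is $C^1$ up to $0$ because $|w''|\le C\psi^{-1/2}$. It depends continuously and monotonically on $F$.

For $F=0$ we have $w\le w_j$, hence $\cA(w)\le A_j<A_{j+1}$. As $F\to\infty$, $w$ tends to infinity at each $\psi_1>0$. Otherwise $w$ would stay bounded on $(0,\psi_1)$ while $w''\to-\infty$ uniformly there, which is impossible. Hence $\cA(w)\to\infty$, and \eqref{eq:step} holds for some $F_{j+1}>0$. In particular $A_j,\al_j,P_j$ are nondecreasing in $j$.

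\emph{Bound for $\phi_j$.} Let $F_j^*=\max_{i\le j}F_i$. By \eqref{eq:step}, $w_{j+1}-w_j=2k(F_{j+1}-\phi_{j+1})$. Thus $\phi_{j+1}$ is bounded, $\phi_{j+1}(0)=F_{j+1}$, and
$$k\phi_{j+1}''=\frac{\phi_{j+1}}{u_{j+1}}-\frac{\phi_j}{u_j}.$$
Assume $\phi_j\le F_j^*$. Where $\phi_{j+1}>F_{j+1}^*$ we have $u_{j+1}<u_j$, so $\phi_{j+1}''>0$. This set is therefore empty. By induction, $0\le\phi_j\le F_j^*$ for all $j$.

\emph{Bounds for $\sigma_j$ and $A_j$.} We omit the index $j$. The function $\omega$ decreases from $1+\sigma$ to $1$, and $\int(\omega-1)d\psi\le P$. Since $\omega'=-\phi/u\ge-F^*/\sqrt{2\psi}$,
\begin{equation}\label{eq:sig}
P\ge\int_0^\infty\big(\sigma-F^*\sqrt{2\psi}\big)_+d\psi=\frac{\sigma^3}{6(F^*)^2}.
\end{equation}
Regard $m=1-1/\omega$ as a function of $u$. Then $0\le m\le\min(1,\sigma)$, and
$$\int m\,du=\int(\omega-1)dy=A,\qquad \int um\,du=\int(\omega-1)d\psi\le P.$$
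The second integral is smallest when the mass of $m$ is placed next to $u=0$. This gives the last inequality in \eqref{eq:pl}.

\emph{Bound for $F_j^*$.} Since $\bar F_j$ is nondecreasing, it suffices to consider an index with $F_j=F_j^*=:F$. By the convexity of $w\mapsto w^{-1/2}$,
$$\al_j=\frac1k\int\big(w_{j-1}^{-1/2}-w_j^{-1/2}\big)d\psi\ge\int\frac{F-\phi_j}{u_j^3}\,d\psi=\int\frac{F-\phi_j}{u_j^2}\,dy.$$
Now $0\le\phi_j\le F$ and $\int\phi_j\,dy=\sigma_j$. Also $u_j\le y+A_j$, because $u_j-y$ increases to $A_j$. Therefore
$$\al_j\ge\int_{\sigma_j/F}^\infty\frac{F\,dy}{(y+A_j)^2}=\frac F{A_j+\sigma_j/F}.$$
With \eqref{eq:sig}, this gives $F\le\al_jA_j+\al_j(6P_j/F)^{1/3}$. Hence $F\le\bar F_j$.
\end{proof}

\subsection{The free interaction}

The next solution is known in the formal theory as the expansive free interaction.

\begin{proposition}\label{prop:free}
There are $x_*\in(0,+\infty]$ and a solution of \eqref{eq:VM} on $(-\infty,x_*)$ with $w(x,0)=0$, satisfying the equation almost everywhere, such that the following hold.

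1. $A,\al,P$ are positive, nondecreasing and locally Lipschitz. The function $w$ is concave in $\psi$, $2\psi\le w\le2\psi+2P$, and \eqref{eq:pl} holds.

2. For $x\le0$, the functions $A,\al,P$ are comparable and $\bar F+\sigma\le CA$. In particular $A(x-t)\le e^{-ct}A(x)$ for $x\le0\le t$.

3. $P\le C(1+A^2)$ on $(-\infty,x_*)$, and $A\to+\infty$ as $x\to x_*$.
\end{proposition}

\begin{proof}
The sequence $N_j=A_j+\al_j+P_j$ increases from $k$ to infinity. Since $\bar F_{j+1}$ is sublinear in $P_{j+1}$, Lemma \ref{lem:plate} gives $N_{j+1}-N_j\le C_RkN_j$ as long as $N_j\le R$ and $k$ is small. Interpolate linearly with step $k$, and place $x=0$ at the first index with $N_j\ge1$. The starting point then tends to $-\infty$ as $k\to0$.

Along a subsequence, $(A,\al,P)$ converges locally uniformly on an interval $(-\infty,x_*)$. The limit satisfies $N(0)=1$ and $N\to\infty$ as $x\to x_*$. We also have
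$$|w_j-w_{j-1}|\le2k\bar F_j,\qquad |w_j''|\le2\bar F_j/\sqrt{2\psi}.$$
Hence $w$ and $\omega$ converge locally uniformly as well. The limit solves \eqref{eq:VM} and satisfies the inequalities of Lemma \ref{lem:plate}.

Let $x\le0$. Then $\bar F\le CN$ and $N'\le CN$. By monotonicity, $A(x)\ge\al(x-1)$ and $\al(x)\ge P(x-1)$. Therefore
$$A(x)\ge\tfrac13N(x-2)\ge cN(x)>0.$$
By \eqref{eq:pl}, $A^3\le7\bar FP^2$. So $P\ge cN$, and then $\al(x)\ge P(x-1)\ge cN(x)$. Finally $\sigma^3\le CN^3$. This proves parts 1 and 2.

For $x\ge0$ we have $\al\ge\al(0)>0$, so $F\le\bar F$ gives $dP/dA\le2A+CP^{1/4}$. Hence $P\le C(1+A^2)$. If $A$ were bounded, so would be $P$. So would be $\al$, because $\al=P$ or $(\al^2)'=2PA'$. This contradicts $N\to\infty$.
\end{proof}

\subsection{An Abel equation for the pressure}

Put $z=\sqrt{2\psi}$, so that $\sqrt{2\psi}\,\pa_\psi^2=\pa_zz^{-1}\pa_z$. Let $h=\frac12w-\psi$. For any constant $\tau_0>0$,
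$$\pa_xh-\sqrt{\tau_0}\,\pa_z(z^{-1}\pa_zh)=F-E,\qquad E=\Big(1-\frac{\sqrt{\tau_0}\,z}u\Big)\phi .$$
The equation $\pa_t\gamma=\pa_z(z^{-1}\pa_z\gamma)$, with $\gamma(t,0)=0$ and $\gamma(0,z)=z^{-2}$, has the solution
$$\gamma=c\,z^2t^{-4/3}\,{}_1F_1\Big(\frac43;\frac53;-\frac{z^3}{9t}\Big).$$
The asymptotic expansion of Kummer's function gives
\begin{equation}\label{eq:gam}
0\le\gamma\le\frac{Cz^2}{(t+z^3)^{4/3}},\qquad |\pa_t\gamma|\le\frac{Cz^2}{(t+z^3)^{7/3}}.
\end{equation}
By scaling, $\int\gamma\,dz$ is a multiple of $t^{-1/3}$.

We have $0\le h\le\min(P,\frac12\sigma z^2)$, and $P,\sigma,\phi$ decay exponentially as $x\to-\infty$. We may therefore test the equation for $h$ against $\gamma(\sqrt{\tau_0}(x-s),z)$. This yields
\begin{equation}\label{eq:Abel}
\frac{I^{2/3}F(x)}{\mu\,\tau_0^{1/6}}=\int_0^\infty\frac{h(x,z)}{z^2}dz+\int_{-\infty}^x\!\int_0^\infty\gamma\big(\sqrt{\tau_0}(x-s),z\big)E(s,z)\,dz\,ds ,
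\end{equation}
where $I^\nu f(x)=\Gamma(\nu)^{-1}\int_0^\infty t^{\nu-1}f(x-t)dt$ and $\mu$ is a universal constant. To find $\mu$, apply the identity to the exact solution $h=e^x(1-\Ai'(z)/\Ai'(0))$, for which $\tau_0=1$, $E=0$ and $F=e^x$. Since $\int_0^\infty\Ai=\frac13$, we get $\mu=-3\Ai'(0)$.

\begin{lemma}\label{lem:reg}
$F$ is locally H\"older continuous on $(-\infty,x_*)$. The function $\phi$ is continuous up to $\psi=0$, and $\phi(x,0)=F(x)$.
\end{lemma}

\begin{proof}
Fix $x_0$, take $\tau_0=\tau(x_0)$, and let $r=|x-x_0|$ be small. The constants below are locally uniform in $x_0$. We know that $|w/z^2-\tau|\le Cz$ and $|\pa_xw|\le C$. Taking $z=r^{1/3}$, we get $|\tau(x)-\tau_0|\le Cr^{1/3}$. Consequently
\begin{gather*}
|w(x,\cdot)-w(x_0,\cdot)|\le C\min(r,r^{1/3}z^2),\\
|E(s,z)|\le C\bar F(s)\min(1,|s-x_0|^{1/3}+z).
\end{gather*}
By the mean value theorem,
$$A(x)-A(x_0)=\int_0^\infty\frac{h(x,z)-h(x_0,z)}{\tau_0^{3/2}z^2}\Big(1+O\big(\min(1,r^{1/3}+z)\big)\Big)dz .$$
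Since $A$ is Lipschitz, the first term on the right of \eqref{eq:Abel} changes by $O(r\ln\frac1r)$ between $x_0$ and $x$.

The same is true of the second term. Indeed, by \eqref{eq:gam}, the region $s\ge x_0-2r$ contributes at most
$$C\int_0^{3r}\big(r^{1/3}t^{-1/3}+|\ln t|\big)dt,$$
and the remaining region contributes at most $Cr\int_r^\infty t^{-1}e^{-ct}dt$.

Thus $I^{2/3}F$ is locally $C^\beta$ for every $\beta<1$. Abel's inversion formula, in Marchaud's form, shows that $F$ is locally $C^{\beta-2/3}$ when $\beta>2/3$. By the interior Schauder estimates, $\phi$ is continuous in $\psi>0$.

Now let $e=r^{-1}(B(x,\psi)-B(x+r,\psi))$, which tends to $\phi$ as $r\to0$. It is bounded, and $e(x,0)\to F(x)$ locally uniformly. It satisfies
$$|\pa_xe-u(x+r,\psi)\pa_\psi^2e|\le C/\psi .$$
The same operator applied to $\psi^{1/4}$ is at least $c\psi^{-5/4}$. So for each $\varepsilon>0$ and small $r$, the maximum principle gives
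$$|e-F(x_0)|\le\varepsilon+C_\varepsilon\big(\psi^{1/4}+(x-x_0)^2\big)$$
in a fixed neighborhood of $(x_0,0)$. Letting $r\to0$ and then $\varepsilon\to0$ completes the proof.
\end{proof}

\begin{proposition}\label{prop:up}
As $x\to-\infty$, we have $A\sim be^{\kappa x}$ and $P\sim b\kappa^ne^{\kappa x}$ for some $b>0$.
\end{proposition}

\begin{proof}
Take $\tau_0=1$ and $x\le0$. Then $|E|\le\sigma\bar F\le CA^2$ and $\int hz^{-2}dz=A(1+O(\sigma))$. So \eqref{eq:Abel} gives $I^{2/3}F=\mu A+O(A^2)$. Applying $I^{1/3}$ and then $I^n$, we obtain, with $\nu=n+\frac13$,
\begin{equation}\label{eq:conv}
P=\mu I^{1/3}A+O(A^2),\qquad A=\mu I^\nu A+O(A^2).
\end{equation}
Since $\kappa^\nu=\mu$, the function $\pi(t)=\mu t^{\nu-1}e^{-\kappa t}/\Gamma(\nu)$ is a probability density on $\R_+$. The function $a=e^{-\kappa x}A$ satisfies
$$a=\pi*a+O(Aa),\qquad |a'|\le Ca,\qquad a(x-t)\le e^{(\kappa-c)t}a(x).$$
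Hence every limit of $a(x_i+\cdot)/a(x_i)$, with $x_i\to-\infty$, is a positive solution of $\tilde a=\pi*\tilde a$ on $\R$. By the Choquet--Deny theorem \cite{CD}, such a solution is a mixture of exponentials $e^{\lambda x}$ with $\lambda$ real and $\int e^{-\lambda t}\pi\,dt=1$. Only $\lambda=0$ qualifies, so $\tilde a=1$.

Let $\bar\pi(t)=\int_t^\infty\pi$ for $t>0$, and let $m=\bar\pi*a$. We have just shown that $m/a\to\int\bar\pi$. Also $m'=a-\pi*a=O(Am)$, and $A$ is integrable at $-\infty$. So $m$, and therefore $a$, has a positive limit. The statement for $P$ follows from \eqref{eq:conv}.
\end{proof}

\section{The flow in the wake}

We now cut the plate at a point $s<x_*$ of the free interaction, and measure $x$ from that point. In this section and the next, the index $0$ refers to the values of the free interaction at $s$, and $\tau$ is its wall shear there. We write
$$q=u|_{\psi=0},\qquad W=B-B|_{\psi=0},$$
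so that $w=q^2+2W$. Recall that $W_0$ is concave, $1\le W_0'\le\tau$, and $\psi-P_0\le B_0\le\psi$.

\subsection{The discrete problem and the absence of reverse flow}

Fix $0<k\le1$ and let $x_j=jk$. Given the data at step $j$, set $A_{j+1}=A_j+k\max(\al_j,0)$. Solve the linear problem
\begin{equation}\label{eq:wstep}
B_{j+1}-B_j=ku_jB_{j+1}'',\qquad B_{j+1}'(0)=0,\qquad B_{j+1}-\psi\ \text{bounded}.
\end{equation}
Choose $P_{j+1}$ so that $w_{j+1}=2(B_{j+1}+P_{j+1})$ satisfies $\cA(w_{j+1})=A_{j+1}$. Finally put
$$\al_{j+1}=P_{j+1}\ \ (n=1),\qquad \al_{j+1}=\al_j+kP_{j+1}\ \ (n=2).$$

\begin{lemma}\label{lem:wake}
This scheme is uniquely defined for all $j$, and $A_j,\al_j,P_j$ depend continuously on $s$. Moreover,
\begin{gather}
B_j\ge\psi-P_0,\qquad 0\le\omega_j\le\tau,\qquad W_j\le W_0,\label{eq:W}\\
q_j\ge A_j-A_0,\qquad u_j\ge\tfrac13\sqrt\psi .\label{eq:low}
\end{gather}
\end{lemma}

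\begin{proof}
We argue by induction. Suppose that $d$ is bounded above, $d\le ku_jd''$ and $d'(0)\ge0$. Then $d\le0$; otherwise $d$ would be increasing and strictly convex on a half line. Since $1/u_j$ is integrable at $0$, this comparison principle gives a unique solution of \eqref{eq:wstep}. It lies between $\psi-P_0$ and $\sqrt{\psi^2+\rho^2}$ for $\rho$ large.

Its derivative satisfies
\begin{equation}\label{eq:om}
\omega_{j+1}-\omega_j=k(u_j\omega_{j+1}')',\qquad \omega_{j+1}(0)=0,\qquad \omega_{j+1}(\infty)=1.
\end{equation}
So $0\le\omega_{j+1}\le\tau$. Comparison with the constant $B_j(0)$ gives $B_{j+1}(0)\ge B_j(0)$. Hence
$$ku_jW_{j+1}''\ge W_{j+1}-W_j\ge W_{j+1}-W_0 .$$
Since $W_0$ is concave, $W_{j+1}-W_0$ is convex where it is positive. It is bounded and vanishes at $0$, so it is nonpositive. This proves \eqref{eq:W}.

We have $W_{j+1}\ne W_0$, since their slopes at $0$ differ. So the function $q\mapsto\cA(q^2+2W_{j+1})$ increases continuously from a limit below $A_0$ to $+\infty$. Since $A_{j+1}\ge A_0$, it equals $A_{j+1}$ for exactly one $q_{j+1}>0$. This defines $P_{j+1}$.

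We now omit the index $j+1$. We have $u^2\le u_0^2+q^2$ and $u_0^2\ge2\psi$. Thus Lemma \ref{lem:A}(a) gives $A\le A_0+q$. Next, the inequality $A\ge A_0$ reads $\int(u_0^{-1}-u^{-1})d\psi\ge0$. Since $u$ is nondecreasing in $\psi$,
$$\frac\psi{u(\psi)}\le\int_0^\psi\frac{d\psi'}u\le\int_0^\psi\frac{d\psi'}{u_0}+\int_\psi^\infty\Big(\frac1{u_0}-\frac1u\Big)d\psi'\le\sqrt{2\psi}+q .$$
If $q\le\sqrt\psi$, this gives $u\ge\frac13\sqrt\psi$. Otherwise $u\ge q>\sqrt\psi$. This proves \eqref{eq:low}.

Continuity in $s$ follows at each step from these bounds, from uniqueness, and from Lemma \ref{lem:A}(b).
\end{proof}

\begin{lemma}\label{lem:up}
Let $(\Theta,\beta)$ be either $(\psi,1)$ or $(B_0,\tau)$. Let $M\ge0$ satisfy $P_i+\Theta(0)\le M$ for $i<j$. Then
\begin{equation}\label{eq:upB}
B_j\le\Theta+\beta\big(\sqrt{\psi^2+\rho^2}-\psi\big),\qquad \rho=\beta^{1/3}\big(4x_j^{2/3}+3x_j^{1/2}M^{1/4}\big).
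\end{equation}
Moreover, with $\rho$ corresponding to the first choice,
\begin{equation}\label{eq:PA}
\tfrac12A_j^2-\rho\le P_j\le P_0+\tfrac12A_j^2 .
\end{equation}
\end{lemma}

\begin{proof}
Put $\rho_i^2=\rho^2i/j$ and $R_i=\sqrt{\psi^2+\rho_i^2}$. We show by induction on $i\le j$ that $B_i\le\Theta+\beta(R_i-\psi)$. If this holds for $i$, then $u_i^2\le2\beta(R_{i+1}+M)$. Since $R_{i+1}''=\rho_{i+1}^2/R_{i+1}^3$ and $R_{i+1}\ge\rho_{i+1}$,
$$ku_iR_{i+1}''\le\frac{k\sqrt{2\beta(\rho+M)}}{R_{i+1}}\le\frac{\rho^2}{2jR_{i+1}}\le R_{i+1}-R_i .$$
The middle inequality is $\rho^2\ge2x_j\sqrt{2\beta(\rho+M)}$, which holds by the choice of $\rho$. Also $\Theta$ is concave and $\Theta'(0)\le\beta$. So the comparison principle gives the bound for $i+1$.

With the first choice, $2\psi+2(P_j-P_0)\le w_j\le2\psi+2(P_j+\rho)$. Now \eqref{eq:PA} follows from Lemma \ref{lem:A}(a).
\end{proof}

\subsection{Compactness}

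\begin{lemma}\label{lem:cpt}
Let $k\to0$ and $s_k\to s<x_*$. Suppose that $\al_j\ge0$ and $A_j\le C$ for $x_j\le X$. Then a subsequence converges locally uniformly to a continuous solution of \eqref{eq:VM} on $[0,X]\times[0,\infty)$. This solution takes the data of the free interaction at $s$. It satisfies $\al\ge0$, \eqref{eq:W}, \eqref{eq:low}, \eqref{eq:upB} and \eqref{eq:PA}, and
\begin{equation}\label{eq:lowB}
B\ge\cB-P_0 .
\end{equation}
For $0<x<X$ it is smooth, $\omega(x,0)=0$, $\al>0$, and
\begin{equation}\label{eq:JK}
\al-J\frac{d^n\al}{dx^n}=K,\qquad J=\int_0^\infty\frac{d\psi}{u^3},\qquad K=2\int_0^\infty\frac{\omega^2}{u^4}d\psi .
\end{equation}
\end{lemma}

\begin{proof}
By Lemmas \ref{lem:wake} and \ref{lem:up}, the quantities $P_j$, $\al_j$ and $B_j-\psi$ are bounded. Multiply \eqref{eq:om} by $\omega_{j+1}\zeta^2$, where $\zeta$ is a cutoff equal to $1$ on $[0,R]$. Integrating and summing, we get
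\begin{equation}\label{eq:en}
\sum_jk\int_0^Ru_j(B_{j+1}'')^2\,d\psi\le C_R .
\end{equation}
So the difference quotients of $B$ in $x$ are locally bounded in $L^2$. Since $B$ is uniformly Lipschitz in $\psi$, the interpolants are equicontinuous.

Along a subsequence, $B$ and $A$ converge locally uniformly. By Lemma \ref{lem:A}(b), applied at arbitrary convergent sequences of grid points, $P$ converges uniformly to a continuous function. Hence $u$ and $\al$ converge as well. By \eqref{eq:en}, the limit solves \eqref{eq:VM} almost everywhere.

Since $\al\ge0$ and $\al(0)>0$, we have $q\ge A-A_0>0$ for $x>0$. Thus $u^2\ge c(1+\psi)$ locally in $x>0$, and \eqref{eq:en} shows that the condition $\omega(x,0)=0$ passes to the limit.

Extend $B$ evenly in $\psi$. The equation is uniformly parabolic after rescaling intervals in $\psi$ of length $(1+|\psi|)^{1/4}$ to unit length. The H\"older estimate for nondivergence equations \cite{Lb} shows that $B$ is H\"older continuous in $x$, uniformly in $\psi$. The derivative of $\cA(2(B+P))$ with respect to $P$ is $J>0$. So, by the implicit function theorem, $P$ is as regular in $x$ as $B$ and $A$. Repeated use of the Schauder estimates gives smoothness, with $\pa_xB$ bounded in $\psi$.

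The bound \eqref{eq:lowB} follows from Lemma \ref{lem:com}, using \eqref{eq:cB}, \eqref{eq:low} and the convexity of $\cB$.

Finally, differentiate $\cA(w)=A$ and integrate by parts:
$$\al=\int_0^\infty\frac{F+u\pa_\psi\omega}{u^3}\,d\psi=JF+K .$$
Since $F=d^n\al/dx^n$, this is \eqref{eq:JK}. At an interior zero of $\al\ge0$ we would have $\al'=0$ and $\al''\ge0$. This contradicts $K>0$.
\end{proof}

\subsection{The two ends of the shooting interval}

\begin{lemma}\label{lem:large}
There is $\Lambda\ge2$, independent of $s$ and $k$, with the following property. If $\al_i\ge0$ and $A_i\ge\Lambda(1+x_i)^{1/3}$, then $\al_j>0$ for all $j>i$.
\end{lemma}

\begin{proof}
The sequence $A_j$ is nondecreasing, and $P_0\le C(1+A_0^2)$ by Proposition \ref{prop:free}. So \eqref{eq:PA} allows us to take $M=C(1+A_j)^2$, which gives
$$P_j\ge\tfrac12A_j^2-C\big(x_j^{2/3}+x_j^{1/2}(1+A_j)^{1/2}\big).$$
Hence, for $\Lambda$ large, the inequality
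\begin{equation}\label{eq:half}
A_j\ge\tfrac12\Lambda(1+x_j)^{1/3}
\end{equation}
implies $P_j\ge A_j^2/4$.

As long as \eqref{eq:half} persists after step $i$, we thus have $P_j\ge\Lambda^2/4$, and therefore $\al_j\ge\frac14\Lambda^2\min(1,x_j-x_i)$. Now \eqref{eq:half} holds for $x_i\le x_j\le x_i+2$, because $A_j\ge A_i$. Afterwards $A$ grows at a rate at least $\Lambda^2/4$, which exceeds the growth rate of the right-hand side of \eqref{eq:half}. So \eqref{eq:half} holds for all $j\ge i$.
\end{proof}

\begin{lemma}\label{lem:small}
There is $s_-<0$ such that, for $s=s_-$ and all small $k$, we have $\al_j<0$ for some $x_j\le1$.
\end{lemma}

\begin{proof}
Choose $s_-$ so that $\varepsilon=A_0+\al_0+P_0$ is small. Suppose that $\al_j\ge0$ for all $x_j\le1$, along a sequence $k\to0$. The upper bound in \eqref{eq:PA} and the interaction law give $A_j,\al_j,P_j\le C\varepsilon$ for $x_j\le1$. So Lemma \ref{lem:cpt} yields a solution on $[0,1]$ with $\al\ge0$ and $A,\al\le C\varepsilon$.

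By \eqref{eq:lowB} and \eqref{eq:c12}, at each $x>0$ either $A\ge c_1x^{1/3}$ or $P\le P_0-c_2x^{2/3}$. For $\varepsilon$ small, the first alternative fails on $[\frac12,1]$. Thus $P\le-c_2/2$ there. Since $\al=P$ or $\al'=P$, we get $\al(1)<0$, a contradiction.
\end{proof}

\subsection{The global solution}

\begin{proposition}\label{prop:glob}
For some $s<x_*$, there is a solution as in Lemma \ref{lem:cpt} on $[0,\infty)$, and $A\le\Lambda(1+x)^{1/3}$.
\end{proposition}

\begin{proof}
Choose $s_+\in(s_-,x_*)$ at which the free interaction has $A\ge\Lambda$. For small $k$, the continuous function
$$s\mapsto\min\{\al_j:\ 0\le x_j\le1/k\}$$
is negative at $s_-$ by Lemma \ref{lem:small}, and positive at $s_+$ by Lemma \ref{lem:large}. Let $s_k\in(s_-,s_+)$ be one of its zeros, and let $X_k$ be a grid point where the minimum is attained. By Lemma \ref{lem:large},
$$A_j<\Lambda(1+x_j)^{1/3}\qquad\text{for }x_j<X_k .$$

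We claim that $X_k\to\infty$. Otherwise $X_k\to X<\infty$ along a subsequence. By the upper bound in \eqref{eq:PA} and the interaction law, $A_j$ stays bounded on a slightly longer interval $[0,X+\delta]$. There $\al_j\ge0$. Lemma \ref{lem:cpt} then gives a solution on $[0,X+\delta]$ with $\al(X)=0$. This is impossible, since $\al>0$ on $[0,X+\delta)$.

The proposition now follows from Lemma \ref{lem:cpt} and a diagonal argument.
\end{proof}

\section{Asymptotic behavior of the wake}

In this section we study the solution of Proposition \ref{prop:glob}.

\subsection{Behavior at the edge}

\begin{proposition}\label{prop:edge}
For small $x>0$, we have
$$cx^{2/3}\le P_0-P(x)\le Cx^{2/3},\qquad cx^{1/3}\le q(x)\le Cx^{1/3}.$$
\end{proposition}

\begin{proof}
Put $\tilde B=B+P_0$ and $\tilde P=P-P_0$. Then $w=2(\tilde B+\tilde P)$ and $\tilde B(0,\cdot)=W_0$. Fix a small $x$, and let
$$M=\max_{[0,x]}\tilde P\ge0,\qquad r=M+x^{2/3}.$$
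By continuity, $r\to0$ as $x\to0$. The second choice in \eqref{eq:upB} gives $u\le C\sqrt{\psi+r}$ on $[0,x]$. Also $-C\psi^{-1/2}\le W_0''\le0$ and $W_0'\ge1$. So Lemma \ref{lem:com} gives
$$\tilde B(x',\psi)\ge W_0(\psi+r)-W_0(r)-Cx'+\cB(x',\psi)-\psi\qquad(0\le x'\le x).$$
Consequently the function $e=\frac12w(x,\cdot)-W_0$ satisfies
$$e\ge\tilde P(x)+\cB-\psi-Cr\min\big(1,\sqrt{\psi+r}\big).$$
Note also that $M+\cB-\psi\ge cr$ for $\psi\le r$. This is clear if $M\ge x^{2/3}$. Otherwise it follows from $g(2)>2$.

Suppose that $\tilde P(x)\ge M-\delta x^{2/3}$, where $\delta$ is small. Then $e\ge cr$ on $[0,r]$, and $e\ge-\delta r-Cr\min(1,\sqrt\psi)$ on $[r,\infty)$. Since $\psi\le W_0\le\tau\psi$,
$$A(x)-A_0=\int_0^\infty\Big(\frac1{\sqrt{2W_0}}-\frac1{\sqrt{2W_0+2e}}\Big)d\psi\ge(c-C\delta)\sqrt r-Cr\ln\frac1r .$$
But $A(x)-A_0\le Cx\le Cr^{3/2}$. For a fixed small $\delta$ and small $x$, this is a contradiction. Hence $\tilde P(x)<M-\delta x^{2/3}$ for all small $x>0$. The maximum defining $M$ is therefore attained only at $0$. So $M=0$ and $\tilde P\le-\delta x^{2/3}$.

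With $M=0$, the bounds \eqref{eq:upB} and \eqref{eq:lowB} give
$$g(0)x^{2/3}\le\tilde B(x,0)\le Cx^{2/3},\qquad \tilde B\le W_0+Cx^{4/3}/\psi .$$
Since $0\le\frac12q^2=\tilde B(x,0)+\tilde P$, we get $\tilde P\ge-Cx^{2/3}$ and $q\le Cx^{1/3}$. Moreover, for a large constant $R$, we have $W\le W_0-cx^{2/3}$ when $\psi\ge Rx^{2/3}$. Using $W\le W_0$ elsewhere, and Lemma \ref{lem:A}(a), we find
$$0\le A-A_0\le q-\int_{Rx^{2/3}}^\infty\frac{W_0-W}{(2W_0+q^2)^{3/2}}\,d\psi\le q-cx^{1/3}.\qedhere$$
\end{proof}

\subsection{Convergence to Goldstein's solution}

For $\lambda\ge1$, define
$$B_\lambda=\frac{B(\lambda x,\lambda^{2/3}\psi)}{\lambda^{2/3}},\qquad P_\lambda=\frac{P(\lambda x)}{\lambda^{2/3}},\qquad A_\lambda=\frac{A(\lambda x)}{\lambda^{1/3}}.$$
These functions solve \eqref{eq:VM}, except that the interaction law becomes
\begin{equation}\label{eq:lawl}
P_\lambda=\lambda^{-n-1/3}\,\frac{d^nA_\lambda}{dx^n}.
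\end{equation}

\begin{proposition}\label{prop:far}
As $\lambda\to\infty$, we have $P_\lambda\to0$ and $A_\lambda\to A_*x^{1/3}$, and $u_\lambda$ converges to Goldstein's solution \eqref{eq:Gold}. The convergence is locally uniform in $x>0$, $\psi\ge0$.
\end{proposition}

\begin{proof}
Put $\xi=x+1/\lambda$. By Proposition \ref{prop:glob}, \eqref{eq:upB}, \eqref{eq:PA} and \eqref{eq:lowB},
\begin{equation}\label{eq:resc}
\begin{gathered}
0\le A_\lambda\le\Lambda\xi^{1/3},\qquad |P_\lambda|\le C\xi^{2/3},\\
\cB-\lambda^{-2/3}P_0\le B_\lambda\le\sqrt{\psi^2+C\xi^{4/3}} .
\end{gathered}
\end{equation}
The bounds $0\le\omega_\lambda\le\tau$ and $u_\lambda\ge\frac13\sqrt\psi$ are invariant under the scaling. So the continuous version of \eqref{eq:en} holds uniformly in $\lambda$, and $B_\lambda$ is equicontinuous.

Along a subsequence, $B_\lambda\to B_\infty$ locally uniformly, and the monotone functions $A_\lambda$ converge pointwise to some $A_\infty$. By Lemma \ref{lem:A}(b), $P_\lambda$ converges pointwise. By \eqref{eq:lawl}, its limit vanishes almost everywhere. Hence $A_\infty=\cA(2B_\infty)$ almost everywhere.

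The right-hand side is continuous and $A_\infty$ is monotone, so the equality holds for all $x>0$. Monotone functions with a continuous limit converge locally uniformly. Applying Lemma \ref{lem:A}(b) again, we find that $P_\lambda\to0$ locally uniformly in $x>0$.

By \eqref{eq:resc}, $u_\infty=\sqrt{2B_\infty}$ is positive for $x>0$. Its even extension is a solution of
$$\pa_xu=\pa_\psi(u\pa_\psi u)\quad\text{in }\R_+\times\R,\qquad u(0,\psi)=\sqrt{2|\psi|}.$$
Nonnegative solutions of the porous medium equation are determined by their initial trace \cite{DK}. So $u_\infty$ does not depend on the subsequence, and it is invariant under the scaling. In the physical variables it has the form \eqref{eq:Gold}. The solution of \eqref{eq:Gold} is unique, because the solutions with different values of $G'(0)>0$ are rescalings of each other.
\end{proof}

\begin{proposition}\label{prop:slope}
As $x\to+\infty$, we have $\al\sim\frac13A_*x^{-2/3}$ and $P\to0$.
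\end{proposition}

\begin{proof}
The functions $\omega_\lambda$ are bounded solutions of $\pa_x\omega=\pa_\psi(u_\lambda\pa_\psi\omega)$ which vanish at $\psi=0$. Near $x=1$ we have $u_\lambda^2\ge c(1+\psi)$. By the De Giorgi--Nash estimate \cite{Lb}, $\omega_\lambda$ converges locally uniformly there. Dominated convergence in \eqref{eq:JK} gives
$$J\sim J_*x^{-1/3},\qquad K\sim K_*x^{-2/3},\qquad J_*>0 .$$
For Goldstein's solution $F=0$, so $\al=K$. Hence $K_*=A_*/3$.

Fix $\varepsilon>0$ and let $d=\pm(\al-K_*x^{-2/3})-\varepsilon x^{-2/3}$. By \eqref{eq:JK}, for large $x$,
$$J\,\frac{d^nd}{dx^n}\ge d+\frac\varepsilon2x^{-2/3}.$$
Suppose that $d>0$ at arbitrarily large points. Then $d>0$ and $d'\ge0$ at some large point. For $n=1$ this is immediate. For $n=2$, either $d$ passes from a nonpositive to a positive value, or $d$ is eventually positive; in the second case $d''\ge c\varepsilon x^{-1/3}$ and $d'\to+\infty$. From that point on, $d$ grows at least exponentially. This is impossible, since $|P|\le C(1+x)^{2/3}$ and $\al=P$ or $\al'=P$. So $d\le0$ for large $x$, and $\al\sim K_*x^{-2/3}$.

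For $n=1$, this gives $P=\al\to0$. For $n=2$, \eqref{eq:JK} gives $\al''=o(x^{-1/3})$. Then $P=\al'\to0$ by interpolation between $\al$ and $\al''$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:ex} and \ref{thm:as}}

Let $s$ be given by Proposition \ref{prop:glob}. For $x\le0$, take the free interaction of Proposition \ref{prop:free}, translated so that the point $s$ is at the origin. For $x\ge0$, take the wake of Proposition \ref{prop:glob}. The functions $B,P,A,\al$ are continuous at $x=0$. So $A\in C^n(\R)$ and \eqref{eq:law} holds on $\R$.

Return to the physical variables as in Section \ref{sec:back}. On the plate, Lemma \ref{lem:reg} shows that $\pa_y^2u=-\phi$ is continuous up to the wall, and that $\pa_xw\to0$ as $\psi\to0$, locally uniformly in $x$. Since $u$ is comparable to $\sqrt\psi$ near the wall, \eqref{eq:v} gives $v\to0$ there. In the wake the solution is smooth, and $\pa_yu=v=0$ on $y=0$.

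Upstream we have $0\le u-y\le A\to0$ and $p\to0$. Downstream $p\to0$ by Proposition \ref{prop:slope}. Thus we have a classical solution of \eqref{eq:TD}--\eqref{eq:law}.

The signs in Theorem \ref{thm:ex} follow from Proposition \ref{prop:free} and Lemma \ref{lem:cpt}. In particular, $\sigma>0$ by the last inequality in \eqref{eq:pl}, and $\sigma$ is integrable because $\sigma\le CA$ upstream.

Parts 1 and 2 of Theorem \ref{thm:as} are Propositions \ref{prop:up} and \ref{prop:edge}. Part 3 follows from Proposition \ref{prop:far} at $x=1$, the formula $y=\int_0^\psi d\psi'/u$, and Proposition \ref{prop:slope}. \qed

\begin{thebibliography}{99}

\bibitem{CD} G. Choquet and J. Deny, \emph{Sur l'\'equation de convolution $\mu=\mu*\sigma$}, C. R. Acad. Sci. Paris 250 (1960), 799--801.

\bibitem{DK} B. E. J. Dahlberg and C. E. Kenig, \emph{Non-negative solutions of the porous medium equation}, Comm. Partial Differential Equations 9 (1984), 409--437.

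\bibitem{DM} A.-L. Dalibard and N. Masmoudi, \emph{Separation for the stationary Prandtl equation}, Publ. Math. Inst. Hautes \'Etudes Sci. 130 (2019), 187--297.

\bibitem{Da} P. G. Daniels, \emph{Numerical and asymptotic solutions for the supersonic flow near the trailing edge of a flat plate}, Quart. J. Mech. Appl. Math. 27 (1974), 175--191.

\bibitem{DG} H. Dietert and D. G\'erard-Varet, \emph{On the ill-posedness of the triple deck model}, SIAM J. Math. Anal. 54 (2022).

\bibitem{DGIM} K. G. Duong, T.-E. Ghoul, S. Iyer and Y. Maekawa, \emph{Boundary-layer separation beyond the square-root law}, arXiv:2610.01689.

\bibitem{Go} S. Goldstein, \emph{Concerning some solutions of the boundary layer equations in hydrodynamics}, Proc. Cambridge Philos. Soc. 26 (1930), 1--30.

\bibitem{HR} R. J. Hakkinen and N. Rott, \emph{Similar solutions for merging shear flows II}, AIAA J. 3 (1965).

\bibitem{Iy} S. Iyer, \emph{On global-in-$x$ stability of Blasius profiles}, Arch. Ration. Mech. Anal. 237 (2020), 951--998.

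\bibitem{IM} S. Iyer and Y. Maekawa, \emph{Local rigidity of the Couette flow for the stationary triple-deck equations}, arXiv preprint, 2024.

\bibitem{IV} S. Iyer and V. Vicol, \emph{Real analytic local well-posedness for the triple deck}, Comm. Pure Appl. Math. 74 (2021).

\bibitem{JLY} H. Jia, Z. Lei and C. Yuan, \emph{Sharp asymptotic stability of Blasius profile in the steady Prandtl equation}, arXiv:2408.13747.

\bibitem{Lb} G. M. Lieberman, \emph{Second Order Parabolic Differential Equations}, World Scientific, 1996.

\bibitem{Li} M. J. Lighthill, \emph{On boundary layers and upstream influence II. Supersonic flows without separation}, Proc. Roy. Soc. London Ser. A 217 (1953), 478--507.

\bibitem{Me} A. F. Messiter, \emph{Boundary-layer flow near the trailing edge of a flat plate}, SIAM J. Appl. Math. 18 (1970), 241--257.

\bibitem{ML} A. F. Messiter and A. Li\~n\'an, \emph{The vertical plate in laminar free convection: effects of leading and trailing edges and discontinuous temperature}, Z. Angew. Math. Phys. 27 (1976), 633--651.

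\bibitem{Ne} V. Ya. Neiland, \emph{Theory of laminar boundary layer separation in supersonic flow}, Fluid Dynamics 4 (1969).

\bibitem{OS} O. A. Oleinik and V. N. Samokhin, \emph{Mathematical Models in Boundary Layer Theory}, Chapman \& Hall/CRC, 1999.

\bibitem{Pl} L. Planti\'e, Doctoral thesis on the lower deck problem of triple-deck theory, Universit\'e Bordeaux I, 1997.

\bibitem{Se} J. Serrin, \emph{Asymptotic behaviour of velocity profiles in the Prandtl boundary layer theory}, Proc. Roy. Soc. London Ser. A 299 (1967), 491--507.

\bibitem{SWZ} W. Shen, Y. Wang and Z. Zhang, \emph{Boundary layer separation and local behavior for the steady Prandtl equation}, Adv. Math. 389 (2021), 107896.

\bibitem{Sm} F. T. Smith, \emph{A note on a wall jet negotiating a trailing edge}, Quart. J. Mech. Appl. Math. 31 (1978).

\bibitem{St} K. Stewartson, \emph{On the flow near the trailing edge of a flat plate II}, Mathematika 16 (1969), 106--121.

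\bibitem{SW} K. Stewartson and P. G. Williams, \emph{Self-induced separation}, Proc. Roy. Soc. London Ser. A 312 (1969), 181--206.

\bibitem{WZ} Y. Wang and Z. Zhang, \emph{Asymptotic behavior of the steady Prandtl equation}, arXiv:2109.02848.

\end{thebibliography}

\end{document}
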